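\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\db}{\,\bar{\mathrm d}}
\newcommand{\pa}{\partial}
\newcommand{\pp}{\operatorname{pp}}
\newcommand{\Wall}{\operatorname{Wall}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title[Multipoint distributions of the directed geodesic]{Multipoint Distributions of the Directed Geodesic\\ as Integrals of KP Tau Functions}
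\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This work computes all finite-dimensional distributions of the directed geodesic, the scaling limit of optimal paths in the KPZ universality class. Exact formulas were previously available at a single time. Given any number of space-time points, we find the probability that the geodesic passes to the left of each of them, jointly with the passage times to these points. The answer is a contour integral of Fredholm determinants with an explicit kernel, and each determinant solves the KP equation in the endpoint of the geodesic.

The derivation starts from Brownian last passage percolation, where we find a determinantal transition density for the passage profile together with the origin of one geodesic. A junction identity then shows that forcing the geodesic to one side of a point preserves the determinantal form, up to a rational twist in the spectral variable. Iterating it gives an exact formula at every finite size, and this formula converges under KPZ scaling.
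\end{abstract}

\maketitle

\section{Introduction}

\subsection{Geodesics in the KPZ universality class}

A last passage model carries two random objects: a height, which is the largest weight of a directed path to a given point, and the path that achieves it. Dauvergne, Ortmann, and Vir\'ag \cite{DOV} proved that in Brownian last passage percolation the two converge together. The weights converge to the \emph{directed landscape} $\mathcal L(x,s;y,t)$. The maximizing path converges to a random continuous curve $\Pi$, the \emph{directed geodesic}. Its law is expected to describe optimal paths and low-temperature polymers throughout the class.

The height is by now exactly solved in great generality, and its distribution functions are tied to classical integrable equations. It is natural to ask whether the law of the curve $\Pi$ can be computed as well, and whether the same equations govern it. This work answers both questions.

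\subsection{Overview of the main results}

We give a formula for
\[
\PP\bigl(\Pi(s_1)<x_1,\dots,\Pi(s_k)<x_k\bigr)
\]
for every $k$ and all times and positions (Theorem~\ref{thm:main}). It is built from Fredholm determinants, and each of these is a tau function of the Kadomtsev--Petviashvili (KP) equation (Theorem~\ref{thm:KP}).

The mechanism has three parts. First, the transition density of the passage profile, marked by the origin of one geodesic, is an integral of a single determinant over an auxiliary parameter $u$ (Proposition~\ref{prop:marked}). Second, two such densities can be composed under the constraint that the geodesic lies on one side of a given point. The sum over its possible locations telescopes, and what remains is a difference of two determinants (Theorem~\ref{thm:junction}). Third, a triangular change of basis turns the determinant produced by a chain of such junctions into a Fredholm determinant (Proposition~\ref{prop:fredholm}). Its kernel has Gaussian decay along every contour, so the scaling limit follows by dominated convergence.

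\subsection{Formulas for KPZ geodesics: state of the art}

At a fixed time, the height has Fredholm determinant distributions for general initial data \cite{MQR}. At several times, its distributions are contour integrals of Fredholm determinants \cite{JR,Liu-multi,LL}. Determinants of both kinds are governed by the KP equation \cite{QR,BPS}. Rodriguez \cite{Rod} derived closed equations for eighteen models, the KPZ fixed point among them, from the non-abelian Hirota--Miwa system and its scaling limits. All of these results concern heights.

Much less is known about the geodesic. The law of the endpoint of the point-to-line geodesic was found by Moreno Flores, Quastel, and Remenik \cite{MFQR} and by Schehr \cite{Sch}. The position of the semi-infinite geodesic at a fixed time is described by the KPZ scaling function; see \cite{RV}. The result closest to ours is due to Liu \cite{Liu-geo}, who computed the joint density of $\Pi(s)$ and the weights of the two halves of the geodesic. Each of these formulas involves one time, and to our knowledge none was available for two.

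The passage from one time to two changes the problem. The position $\Pi(s)$ maximizes a sum of two independent Airy processes, so it is a functional of objects with known laws. The pair $(\Pi(s_1),\Pi(s_2))$ depends on the landscape between times $s_1$ and $s_2$ with both endpoints free, and the height formulas do not describe that field.

\subsection{Previous work: origins of the method}

The unmarked transition density used below is Warren's determinant \cite{War}. Johansson \cite{Joh17,Joh19} composed such determinants under a height constraint by integrating by parts, and Theorem~\ref{thm:junction} extends his argument to marked densities. The change of basis in \S\ref{sec:chain} follows the idea of Johansson and Rahman \cite{JR}. The parameter $u$ plays the part of the auxiliary rapidity in the nested Bethe ansatz; for transition probabilities of exclusion processes with second class particles, see \cite{CS,TW,dGMW}. The marked density for reflected Brownian motions, the junction identity, and the resulting formulas appear to be new.

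\subsection{Main results of this work}\label{sec:main}

Fix $k\ge2$, times $0=s_0<s_1<\dots<s_{k+1}$, positions $x_0=0,x_1,\dots,x_{k+1}$, and heights $a_0=0,a_1,\dots,a_{k+1}$. Let $\Pi$ be the directed geodesic from $(0,0)$ to $(x_{k+1},s_{k+1})$, and set $h_\ell=\mathcal L(0,0;x_\ell,s_\ell)$. Throughout, $\db z=\mathrm dz/(2\pi\ii)$, vertical lines are oriented upward, and circles are oriented counterclockwise.

\step{The symbols.} For $0\le\ell\le k$, set
\begin{equation}\label{eq:E}
E_\ell(z)=\exp\bigl(\tfrac13(s_{\ell+1}-s_\ell)z^3+(x_{\ell+1}-x_\ell)z^2-(a_{\ell+1}-a_\ell)z\bigr),
\end{equation}
and write $E_{[i,j)}=E_i\cdots E_{j-1}$, with $E_{[i,i)}=1$.

\step{The contours.} Let $c_*=2+\max_\ell|x_{\ell+1}-x_\ell|/(s_{\ell+1}-s_\ell)$. Choose vertical lines whose real parts are ordered as
\begin{equation}\label{eq:order}
\gamma_0<\gamma_0'<\gamma_1<\dots<\gamma_k<\gamma_k'<-c_*,\qquad c_*<\Gamma_{k+1}<\dots<\Gamma_1 .
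\end{equation}

\step{The propagators.} Let $r_1,\dots,r_k$ be rational functions, called \emph{twists}, and let $\theta_i\in\C\setminus\{0\}$ and $\epsilon_i\in\C$. Put $R_0=1$ and $R_i=\theta_ir_i$, and define
\[
J_0(z,\zeta)=-\frac1{z-\zeta},\qquad
J_i(z,\zeta)=\frac{1-R_i(\zeta)}{z-\zeta}+\epsilon_i\quad(1\le i\le k),\qquad
J_{k+1}(z,\zeta)=\frac1{z-\zeta}.
\]
Set $G_{ii}=J_i$. For $i<j$ and $z$ to the left of $\Gamma_j$, set
\begin{equation}\label{eq:G}
G_{ij}(z,w)=\sum_{q=i}^{j-1}\int_{\Gamma_j}J_j(z,\zeta)\,E_{[q,j)}(\zeta)\,G_{iq}(\zeta,w)\db\zeta .
\end{equation}
Finally, set $G^m_{i,m+1}=G_{i,m+1}$, and for $j>m+1$ set
\begin{equation}\label{eq:Gm}
G^m_{ij}(\omega,w)=\int_{\gamma_m'}\frac{G_{ij}(z,w)}{(z-\omega)\,E_{[m+1,j)}(z)}\db z .
\end{equation}

\step{The kernel.} For $0\le\ell,m\le k$, $w\in\gamma_\ell$, and $\omega\in\gamma_m$, define
\begin{equation}\label{eq:K}
K(\ell,w;m,\omega)=\frac{\one_{\ell>m}}{(w-\omega)\,E_{[m+1,\ell+1)}(w)}
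-\sum_{i=0}^{\ell}\ \sum_{j=\max(i,m+1)}^{k+1}
\frac{G^m_{ij}(\omega,w)}{R_i(w)\cdots R_\ell(w)\,E_{[i,\ell+1)}(w)} .
\end{equation}
Let $\det(I+K)$ be its Fredholm series on $\gamma_0\sqcup\dots\sqcup\gamma_k$ with respect to $\db w$. For the twists below it is holomorphic in the $\theta_i$ and $\epsilon_i$, and we take the Laurent coefficient
\[
\mathcal D(r_1,\dots,r_k)=\bigl[\theta_1^0\cdots\theta_k^0\,\epsilon_1\cdots\epsilon_k\bigr]\det(I+K).
\]
Rescaling $\theta_i$ shows that $\mathcal D$ is unchanged when $r_i$ is multiplied by a nonzero constant.

Given $u_1,\dots,u_{k-1}\in\ii\R$, the twists are
\begin{equation}\label{eq:twists}
r_1(z)=u_1-z,\qquad r_i(z)=\frac{u_i-z}{u_{i-1}-z}\quad(1<i<k),\qquad r_k(z)=\frac1{u_{k-1}-z}.
\end{equation}
For $S\subseteq\{1,\dots,k\}$, let $r^S$ be the list obtained by replacing $r_i$ with $1$ for each $i\notin S$.

\begin{theorem}[Law of the directed geodesic]\label{thm:main}
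On the event $\{\Pi(s_\ell)<x_\ell\text{ for }1\le\ell\le k\}$, the vector $(h_1,\dots,h_{k+1})$ has the continuous sub-probability density
\begin{equation}\label{eq:main}
\mathsf p(\mathbf a)=-\int_{(\ii\R)^{k-1}}\frac{\sum_{S}(-1)^{k-|S|}\,\mathcal D(r^S)}{\prod_{i=2}^{k-1}(u_{i-1}-u_i)}\db u_1\cdots\db u_{k-1}.
\end{equation}
The Fredholm series and the integral converge absolutely. In particular,
\[
\PP\bigl(\Pi(s_1)<x_1,\dots,\Pi(s_k)<x_k\bigr)=\int_{\R^{k+1}}\mathsf p(\mathbf a)\,\mathrm d\mathbf a .
\]
\end{theorem}

As a representative instance, the two-time law is given by the single integral
\[
\mathsf p=-\int_{\ii\R}\Bigl[\mathcal D\bigl(u-z,\tfrac1{u-z}\bigr)-\mathcal D(u-z,1)-\mathcal D\bigl(1,\tfrac1{u-z}\bigr)+\mathcal D(1,1)\Bigr]\db u .
\]
The one-time law is a marginal of this one.

\begin{theorem}[Bilinear equation]\label{thm:KP}
Fix $S$, the $u_i$, $\theta_i$, $\epsilon_i$, and the first $k$ points and heights. As a function of $(s,x,a)=(s_{k+1},x_{k+1},a_{k+1})$, the determinant $\tau=\det(I+K)$ with twists $r^S$ satisfies
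\begin{equation}\label{eq:KP}
\bigl[D_sD_a+\tfrac14D_x^2+\tfrac1{12}D_a^4\bigr]\,\tau\cdot\tau=0,
\end{equation}
where $D_s,D_x,D_a$ are Hirota derivatives.
\end{theorem}

Equation \eqref{eq:KP} is the one satisfied by the one-point distribution of the KPZ fixed point \cite{QR,Rod}. The law of the geodesic is thus a linear superposition of its solutions. We do not claim that $\mathsf p$ itself solves \eqref{eq:KP}.

The junction framework occupies \S\S\ref{sec:junction}--\ref{sec:chain} and uses no probability. It is applied to Brownian last passage percolation in \S\ref{sec:BLPP}, and both theorems are proved in \S\ref{sec:landscape}.

\part*{Part I. The Junction Framework}

\section{The Junction Identity}\label{sec:junction}

\subsection{Function spaces and the junction operator}

Write $\pa=\mathrm d/\mathrm dy$ and $D=-\pa$, and let $\chi_\pm$ be the indicator of $\{\pm y>0\}$. A quantity is called \emph{negligible} as $y\to\pm\infty$ if it is $O(e^{-M|y|})$ for every $M$.

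Let $\mathscr F_q$ be the space of meromorphic functions $\hat F$ on $\C$ whose only singularity is a pole of order at most $q$ at $0$, and which decay faster than any power of $|\operatorname{Im}z|$, uniformly on vertical strips. Given $u\ne0$, let $\mathcal C=\Gamma-\gamma$. Here $\gamma$ is a circle about $0$ with $u$ outside it, and $\Gamma$ is a vertical line to the right of both $\gamma$ and $u$. For $\hat F\in\mathscr F_q$ and a rational function $r$ with finite poles only at $0$ and $u$, define
\begin{equation}\label{eq:calculus}
r(D)F(y)=\int_{\mathcal C}r(z)\hat F(z)e^{-zy}\db z .
\end{equation}
The case $r=1$ defines $F$. These functions grow at most exponentially, and shifting contours gives two further facts.
\begin{enumerate}
\item[(F1)] As $y\to+\infty$, $r(D)F$ is a polynomial plus a negligible term. The polynomial is the contribution of $\gamma$, and it vanishes if $r\hat F$ is regular at $0$.
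\item[(F2)] If $r$ is regular at $u$, then $\mathcal C$ may be replaced by any vertical line in $\Re z<0$, and $r(D)F$ is negligible as $y\to-\infty$.
\end{enumerate}
In particular, $\hat F(z)=\int F(y)e^{zy}\,\mathrm dy$ for $\Re z<0$. We use this formula to define the transform of other functions.

Let $v,v'\in\C$, with $u=1/v$ when $v\neq0$. The \emph{junction operator} with twist $r(z)=(1-v'z)/(1-vz)$ is
\begin{equation}\label{eq:Jop}
\mathcal JF=\chi_-F+\chi_+R(D)F+\epsilon F(0)\delta_0,\qquad R=\theta r .
\end{equation}
By (F1) and (F2), the transform $\widehat{\mathcal JF}$ extends meromorphically to $\C$. Its only singularity is a pole of order at most $q$ at $0$, and it is bounded on vertical strips away from $0$. Hence, for $t>0$, $b\in\R$, and $n\le q$,
\begin{equation}\label{eq:closure}
z^ne^{tz^2/2-bz}\,\widehat{\mathcal JF}(z)\in\mathscr F_{q-n}.
\end{equation}

\subsection{The identity}

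Fix $1\le p<N$. Let $F=(F_1,\dots,F_N)$ with $\hat F_\alpha\in\mathscr F_{N-p}$. Let $H=(H_1,\dots,H_N)$ with
\[
H_l(y)=\int_{\Re z=-c}\hat H_l(z)e^{zy}\db z,
\]
where $c>0$ and $\hat H_l$ decays rapidly on this line. For $m\in\mathbb Z$, define $\pa^mH$ by inserting $z^m$. Each of these functions is $O(e^{-cy})$ on $\R$. With $\beta=(1-vD)^{-1}$, set
\begin{align*}
\Phi_j(\mathbf y)&=\det\bigl[D^{m-p}\beta^{\one_{m\ge j}}F_\alpha(y_m)\bigr]_{m,\alpha=1}^N,\\
\Theta_j(\mathbf y)&=\det\bigl[\pa^{p-m}(1-v'\pa)^{\one_{m\ge j}}H_l(y_m)\bigr]_{m,l=1}^N,\qquad
\Psi_j=\pa_{y_j}\Theta_{j+1}.
\end{align*}
Let $\mathbb W_p=\{y_1<\dots<y_p=0<\dots<y_N\}$, with Lebesgue measure in the $N-1$ free coordinates. Define
\[
Q(r)=\bigl[\theta^{N-p}\epsilon\bigr]\det\Bigl[\int_\R(\mathcal JF_\alpha)H_l\Bigr]_{\alpha,l=1}^N,
\]
where $\mathcal J$ has twist $r$.

\begin{theorem}[Junction identity]\label{thm:junction}
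With $r(z)=(1-v'z)/(1-vz)$,
\begin{equation}\label{eq:junction}
(v-v')\sum_{j=p+1}^N\int_{\mathbb W_p}\Phi_j\Psi_j=Q(r)-Q(1).
\end{equation}
\end{theorem}

\begin{proof}
The operator $\beta$ occurs only at nonnegative arguments. By (F1) and (F2), every integral below converges absolutely, and no boundary terms arise at $\pm\infty$. We call $\{y_m=y_{m-1}\}$ the $m$-th wall, and write $\Wall_m[\,\cdot\,]$ for the integral over this face of $\mathbb W_p$.

\step{Step 1: Telescoping.} The determinants $\Phi_j$ and $\Phi_{j+1}$ differ only in row $j$, and the same holds for $\Theta_j$ and $\Theta_{j+1}$. Since $\beta-1=vD\beta$,
\begin{equation}\label{eq:local}
\Phi_j-\Phi_{j+1}=-v\,\pa_{y_j}\Phi_j,\qquad \Theta_{j+1}-\Theta_j=v'\Psi_j .
\end{equation}
Two rows of $\pa_{y_j}\Phi_j$ are proportional on wall $j+1$, and two rows of $\Psi_j$ coincide on wall $j$. Therefore $\Phi_j=\Phi_{j+1}$ on wall $j+1$, and $\Theta_{j+1}=\Theta_j$ on wall $j$. By \eqref{eq:local} and the Leibniz rule,
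\[
(v-v')\Phi_j\Psi_j=\Phi_j\Theta_j-\Phi_{j+1}\Theta_{j+1}+v\,\pa_{y_j}(\Phi_j\Theta_{j+1}).
\]
The integral of $\pa_{y_j}(\Phi_j\Theta_{j+1})$ equals $\Wall_{j+1}[\Phi_{j+1}\Theta_{j+1}]-\Wall_j[\Phi_j\Theta_j]$, where the first term is absent for $j=N$. Summing over $j>p$, the left side of \eqref{eq:junction} becomes
\begin{equation}\label{eq:three}
\int_{\mathbb W_p}\Phi_{p+1}\Theta_{p+1}-v\Wall_{p+1}[\Phi_{p+1}\Theta_{p+1}]-\int_{\mathbb W_p}\Phi_{N+1}\Theta_{N+1}.
\end{equation}

\step{Step 2: Ordered integrals.} We work in the commutative algebra $\bigoplus_q\wedge^q\C^N\otimes\wedge^q\C^N$ and write $M^{[n]}=M^n/n!$. In this algebra a product of two $N\times N$ determinants is the product of the $N$ tensors formed from corresponding rows. For a matrix $M$ we have $M^{[N]}=\det M$. A product of two simple tensors vanishes if they share a factor.

For vector functions $f,g$ of the kinds occurring above, we claim that
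\begin{equation}\label{eq:ordered}
\int_{y<y_1<\dots<y_n}\prod_{m=1}^n(D^mf\otimes\pa^{-m}g)(y_m)=\Bigl(\int_y^\infty Df\otimes\pa^{-1}g\Bigr)^{[n]}.
\end{equation}
By induction, the integral over $y_2,\dots,y_n$ is $(\int_{y_1}^\infty D^2f\otimes\pa^{-2}g)^{[n-1]}$. Integrating by parts,
\begin{equation}\label{eq:parts}
\int_{y_1}^\infty D^2f\otimes\pa^{-2}g=(Df\otimes\pa^{-2}g)(y_1)+\int_{y_1}^\infty Df\otimes\pa^{-1}g .
\end{equation}
The boundary term is annihilated by the remaining factor $(Df\otimes\pa^{-1}g)(y_1)$. The integrand in $y_1$ is then minus the derivative of the right side of \eqref{eq:ordered}, which proves the claim.

The same induction applies to the variables $y_1<\dots<y_{p-1}<0$. There the boundary terms are annihilated through the second tensor factor, and the result is $(\int_{-\infty}^0D^{-1}F\otimes\pa H)^{[p-1]}$. Row $p$ contributes $e=(F\otimes H)(0)$. One more integration by parts produces the term $(D^{-1}F\otimes H)(0)$, which $e$ annihilates. The first $p$ rows therefore contribute $eM_-^{[p-1]}$, where $M_-=\int_{-\infty}^0F\otimes H$.

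\step{Step 3: The wall term.} Put $n=N-p$, $\tilde F=\beta F$, $\tilde H=(1-v'\pa)H$, and
\[
M_+=\int_0^\infty D\tilde F\otimes\pa^{-1}\tilde H,\qquad e'=(D\tilde F\otimes\pa^{-1}\tilde H)(0).
\]
By \eqref{eq:ordered} and \eqref{eq:parts}, the first two terms of \eqref{eq:three} add up to
\[
eM_-^{[p-1]}\bigl(M_+^{[n]}-ve'M_+^{[n-1]}\bigr)=eM_-^{[p-1]}(M_+-ve')^{[n]},
\]
where we used $e'^2=0$. Integrating by parts twice and using $\tilde F-vD\tilde F=F$ gives
\[
M_+-ve'=(F\otimes\pa^{-1}\tilde H)(0)+v'(\tilde F\otimes H)(0)+\int_0^\infty r(D)F\otimes H .
\]
Both boundary terms are annihilated by $e$. What remains is $eM_-^{[p-1]}(\int_0^\infty r(D)F\otimes H)^{[n]}$, and this is $Q(r)$. The last integral in \eqref{eq:three} is the case $v=v'=0$ of the same computation, so it equals $Q(1)$.
\end{proof}

\section{Chains of Junctions and Fredholm Determinants}\label{sec:chain}

Fix integers $0=p_0<p_1<\dots<p_{k+1}=N$, times $0=\tau_0<\dots<\tau_{k+1}$, and reals $b_0=0,b_1,\dots,b_{k+1}$. Set $n_\ell=p_{\ell+1}-p_\ell$. In this section and the next, the symbols are
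\begin{equation}\label{eq:Efinite}
E_\ell(z)=z^{n_\ell}\exp\bigl(\tfrac12(\tau_{\ell+1}-\tau_\ell)z^2-(b_{\ell+1}-b_\ell)z\bigr).
\end{equation}
Let $\mathcal J_1,\dots,\mathcal J_k$ be junction operators \eqref{eq:Jop}, with data $R_i=\theta_ir_i$ and $\epsilon_i$.

Let $\mu$ and $\nu$ be germs at $0$ with poles of order at most $N$, and write $\pp\mu$ for the principal part. Define
\begin{equation}\label{eq:chain}
\hat f_0=\pp\mu,\qquad \hat F_{i+1}=E_i\hat f_i,\qquad f_i=\mathcal J_iF_i\quad(1\le i\le k),\qquad f_{k+1}=\chi_-F_{k+1}.
\end{equation}
By \eqref{eq:closure}, $\hat F_i\in\mathscr F_{N-p_i}$. The function $\hat f_{k+1}$ is entire, so the pairing
\[
A(\mu,\nu)=\oint\nu(z)\hat f_{k+1}(z)\db z
\]
depends only on the two principal parts. For $z$ near $0$ and $c>0$ we have $\hat f_{k+1}(z)=\int_{\Re\zeta=-c}\hat F_{k+1}(\zeta)(z-\zeta)^{-1}\db\zeta$. Hence
\begin{equation}\label{eq:A}
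A(\mu,z^{l-1-N})=-\int_{\Re z=-c}z^{l-1-N}\hat F_{k+1}(z)\db z,\qquad 1\le l\le N .
\end{equation}
The \emph{chain determinant} is
\[
\mathcal T=\det\bigl[A(z^{-\alpha},z^{l-1-N})\bigr]_{\alpha,l=1}^N .
\]

Define a kernel $K^\circ$ by \eqref{eq:G}--\eqref{eq:K} with the symbols \eqref{eq:Efinite} and three changes.
\begin{enumerate}
\item[(i)] The contours $\gamma_0,\gamma_0',\dots,\gamma_k,\gamma_k'$ are circles about $0$ of increasing radius. All zeros and poles of the twists lie outside them. The lines $\Gamma_j$ keep their order and lie to the right of the circles and of those zeros and poles.
\item[(ii)] The factor $(w-\omega)^{-1}$ in \eqref{eq:K} is multiplied by $1-(\omega/w)^{n_m}$, and the factor $(z-\omega)^{-1}$ in \eqref{eq:Gm} is multiplied by $1-(\omega/z)^{n_m}$.
\item[(iii)] Formula \eqref{eq:Gm} is used for $j=m+1$ as well.
\end{enumerate}

\begin{proposition}[Kernel reformulation]\label{prop:fredholm}
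We have
\[
\mathcal T=\det(I+K^\circ)\prod_{i=1}^kR_i(0)^{N-p_i}.
\]
\end{proposition}

\begin{proof}
\noindent\textit{Step 1: Change of basis.} For $0\le\ell\le k$ and $0\le d<n_\ell$, set
\[
\mu^{\ell,d}(w)=\frac{w^d}{R_0(w)\cdots R_\ell(w)\,E_{[0,\ell+1)}(w)},\qquad
\nu^{\ell,d}(z)=\frac{z^{-d-1}}{E_{[\ell+1,k+1)}(z)} .
\]
Their poles have orders $\alpha$ and $N+1-\alpha$, where $\alpha=p_{\ell+1}-d$ runs once through $1,\dots,N$. Their leading coefficients are $\prod_{i\le\ell}R_i(0)^{-1}$ and $1$. Both changes of basis are triangular, so
\[
\det\bigl[A(\mu^{\ell,d},\nu^{m,d'})\bigr]=\mathcal T\prod_{i=1}^kR_i(0)^{-(N-p_i)} .
\]
Fix $\mu=\mu^{\ell,d}$ and $\nu=\nu^{m,d'}$. Put $\mu_0=\mu$, $\mu_{i+1}=R_iE_i\mu_i$, and $\nu_j=E_{[j,k+1)}\nu$. Then $\mu_{\ell+1}=w^d$, the germ $\mu_i$ is regular for $i>\ell$, and $\nu_j$ is regular for $j\le m$. In the remaining cases,
\[
\mu_i(w)=\frac{w^d}{R_i(w)\cdots R_\ell(w)\,E_{[i,\ell+1)}(w)},\qquad \nu_j(z)=\frac{z^{-d'-1}}{E_{[m+1,j)}(z)} .
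\]

\step{Step 2: Propagation.} Write $\mathcal JF=F-\chi_+(1-R(D))F+\epsilon F(0)\delta_0$, insert \eqref{eq:calculus}, and integrate over $y>0$. For $1\le i\le k+1$ and $z$ outside $\gamma_\ell$ and to the left of $\Gamma_i$, this gives
\[
\hat f_i(z)=\hat F_i(z)+\int_{\Gamma_i}J_i(z,\zeta)\hat F_i(\zeta)\db\zeta-\oint_{\gamma_\ell}J_i(z,w)\hat F_i(w)\db w .
\]
The last integral depends only on $\pp\hat F_i$, and the formula shows that $\pp\hat f_i=\pp(R_i\hat F_i)$ for $i\le k$. By induction, $\pp\hat F_i=\pp\mu_i$. We may therefore replace $\hat F_i$ by $\mu_i$ in the last integral, which then vanishes for $i>\ell$. Also $\hat f_0(z)=-\oint_{\gamma_\ell}J_0(z,w)\mu_0(w)\db w$. The recursion \eqref{eq:G} solves this system:
\[
\hat f_{k+1}(z)=-\sum_{i=0}^\ell\sum_{j=i}^{k+1}E_{[j,k+1)}(z)\oint_{\gamma_\ell}G_{ij}(z,w)\mu_i(w)\db w .
\]
Consequently,
\begin{equation}\label{eq:Adouble}
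A(\mu,\nu)=-\sum_{i=0}^\ell\sum_{j=i}^{k+1}\oint_{\gamma_\ell}\oint_{\gamma_\ell'}\nu_j(z)\,G_{ij}(z,w)\,\mu_i(w)\db z\db w .
\end{equation}

\step{Step 3: Extraction of the identity.} Shrink the $z$-circle in \eqref{eq:Adouble} until it lies inside $\gamma_\ell$. Only the terms with $j=i$ have a pole at $z=w$. Since $\mu_1\nu_1=\mu_0\nu_0$ and $\mu_{i+1}\nu_{i+1}=R_i\mu_i\nu_i$, their residues telescope:
\[
\oint_{\gamma_\ell}\Bigl(\mu_0\nu_0-\sum_{i=1}^\ell(1-R_i)\mu_i\nu_i\Bigr)\db w=\oint_{\gamma_\ell}w^d\,\nu_{\ell+1}(w)\db w .
\]
This integral is $0$ for $\ell<m$ and is $\delta_{dd'}$ for $\ell=m$.

In the shrunken double integrals, the terms with $j\le m$ vanish because $\nu_j$ is regular. In every other term the $z$-circle may be taken to be $\gamma_m'$. Indeed, if $j=i$ then $m<i\le\ell$, so $\gamma_m'$ lies inside $\gamma_\ell$; if $j>i$ there is no pole at $z=w$. Thus
\[
A(\mu^{\ell,d},\nu^{m,d'})=\delta_{\ell m}\delta_{dd'}+\oint_{\gamma_\ell}w^d\,Y(\ell,w;m,d')\db w,
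\]
where
\[
Y=\frac{\one_{\ell>m}\,w^{-d'-1}}{E_{[m+1,\ell+1)}(w)}-\sum_{i=0}^\ell\sum_{j=\max(i,m+1)}^{k+1}\frac1{R_i(w)\cdots R_\ell(w)\,E_{[i,\ell+1)}(w)}\oint_{\gamma_m'}\frac{G_{ij}(z,w)\,z^{-d'-1}}{E_{[m+1,j)}(z)}\db z .
\]

\step{Step 4: Sylvester's identity.} The matrix has the form $I+XY$, and $\det(I+XY)=\det(I+YX)$. The kernel of $YX$ is $\sum_{d'<n_m}Y(\ell,w;m,d')\,\omega^{d'}$. Summing the geometric series gives $K^\circ$.
\end{proof}

\part*{Part II. Model Verifications}

\section{Brownian Last Passage Percolation}\label{sec:BLPP}

\head{System description.} Let $W_1,\dots,W_N$ be independent standard Brownian motions. For initial data $y_1\le\dots\le y_N$, set
\[
X_j(t)=\max\Bigl(y_i+\sum_{m=i}^j\bigl(W_m(t_m)-W_m(t_{m-1})\bigr)\Bigr),
\]
where the maximum is over $i\le j$ and $0=t_{i-1}\le\dots\le t_j=t$. The process $\mathbf X$ is Markov. It solves $\mathrm dX_m=\mathrm dW_m+\mathrm dL_m$, where $L_1=0$ and $L_m$ is continuous and increases only when $X_m=X_{m-1}$. At a fixed positive time, $\mathbf X$ almost surely lies on no wall \cite{War}.

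The \emph{backward path} from $(t,j)$ runs back along line $j$ to the last time at which $X_j=X_{j-1}$, moves to line $j-1$, and repeats. The line on which it reaches time $0$ is its \emph{origin}. Since $L_m$ is constant while the path is on line $m$, the path attains the maximum defining $X_j(t)$.

\subsection{The marked transition density}

\begin{proposition}\label{prop:marked}
Let $1\le i\le N+1$ and $1\le j\le N$. On the event that the backward path from $(t,j)$ has origin at least $i$, the vector $\mathbf X(t)$ has density
\begin{equation}\label{eq:C}
C_{ij}(\mathbf y,\mathbf y')=\oint\det\Bigl[\int_{\mathcal C}z^{l-m}\Bigl(1-\frac zu\Bigr)^{\one_{m\ge i}-\one_{l\ge j}}e^{tz^2/2+z(y_m-y_l')}\db z\Bigr]_{m,l=1}^N\frac{\db u}{u}
\end{equation}
on $\{y_1'<\dots<y_N'\}$. The outer integral is over any circle about $0$.
\end{proposition}

\begin{proof}
\noindent\textit{Step 1: Change of contour.} Write $1-z/u=-(z/u)(1-u/z)$, and extract the powers of $-u$ from the rows $m\ge i$ and the columns $l\ge j$. The determinant becomes $(-u)^{i-j}$ times the determinant with symbols
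\begin{equation}\label{eq:symbols}
z^{l-m}\cdot\begin{cases}z-u,&m\ge i,\ l<j,\\(z-u)^{-1},&m<i,\ l\ge j,\\1,&\text{otherwise.}\end{cases}
\end{equation}
Replace $\mathcal C$ by a vertical line to the left of the $u$-circle. The entries are now holomorphic at $u=0$.

The two matrices differ by the residues at $z=u$, which are $u^{l-m}e^{tu^2/2+u(y_m-y_l')}\one_{m<i}\one_{l\ge j}$. This is a matrix of rank at most one with entries $O(u^{j-i+1})$. It changes the determinant in \eqref{eq:C} by $O(u)$, and so does not affect the $u$-integral. We use the left line for the rest of the proof. With it, $C_{ij}$ is $(-1)^{j-i}$ times the coefficient of $u^{j-i}$ in a power series. In particular, $C_{ij}=0$ for $i>j$.

\step{Step 2: Boundary conditions.} Let $\varphi$ be smooth with compact support in the open chamber, and put $V_i(t,\mathbf y)=\int C_{ij}(\mathbf y,\mathbf y')\varphi(\mathbf y')\,\mathrm d\mathbf y'$. The symbol $z^q$ corresponds to the kernel $D^q\mathsf h_t(y_l'-y_m)$, where $\mathsf h_t$ is the heat kernel and $D^{-1}=-\int_{-\infty}^{\,\cdot}$. Hence $V_i$ is the heat evolution of a finite sum of derivatives and iterated integrals of $\varphi$. It is smooth up to $t=0$, and its derivatives grow at most polynomially.

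In \eqref{eq:C}, the derivative $\pa_{y_m}$ multiplies the symbol of row $m$ by $z$. If $m\ne i$, the result equals row $m-1$ on wall $m$. Row $i$ of $C_{i+1,j}$ minus row $i$ of $C_{ij}$ equals $u^{-1}$ times row $i-1$ on wall $i$. Therefore
\begin{equation}\label{eq:bc}
\pa_{y_m}V_i=0\ \text{ on wall $m$ for }m\neq i,\qquad V_i=V_{i+1}\ \text{ on wall }i .
\end{equation}

\step{Step 3: Initial condition.} Let $i\le j$, $t=0$, and $y_1\le\dots\le y_N$. Only the Taylor coefficients in $u$ of order at most $j-i$ contribute. For $l\ge m$, these coefficients of \eqref{eq:symbols} are polynomials in $z$; in the second case this is because $l-m\ge j-i+1$. So the $(m,l)$ entry is supported on $\{y_l'=y_m\}$ when $l\ge m$, and every entry is supported on $\{y_l'\ge y_m\}$.

Consider a permutation other than the identity, and let $l$ be the largest index that it moves. Column $l$ is matched with a row $m<l$, and row $l$ is matched with a column $l_0<l$. On the support of this term, $y_l'=y_m\le y_l\le y_{l_0}'$. The support is therefore disjoint from that of $\varphi$. The identity permutation has symbol $\prod_{i\le m<j}(z_m-u)$, in which the coefficient of $u^{j-i}$ is $(-1)^{j-i}$. Thus $V_i(0,\cdot)=\one_{i\le j}\,\varphi$ on the closed chamber.

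\step{Step 4: The second class particle.} Start a process $Z$ at $i$. Whenever $2\le Z\le N$ and $X_Z=X_{Z-1}$, increase $Z$ by one, repeating at once if necessary. The states $1$ and $N+1$ are absorbing.

For $2\le i\le j$, the backward path from $(t,j)$ has origin less than $i$ exactly when the walls $i,i+1,\dots,j$ are visited in this order during $[0,t]$. This is the event $\{Z_t>j\}$. For all $i$, then, the origin is at least $i$ if and only if $Z_t\le j$.

By It\^o's formula and \eqref{eq:bc}, $V_{Z_s}(t-s,\mathbf X(s))$ is a martingale. Indeed, $L_Z$ is constant between the jumps of $Z$, the other local time terms vanish, and the value does not change at a jump. Hence $V_i(t,\mathbf y)=\E[\varphi(\mathbf X(t));Z_t\le j]$.
\end{proof}

For $i=1$ the integrand of \eqref{eq:C} is a polynomial in $1/u$, and we recover Warren's density $\det[\pa^{l-m}\mathsf h_t(y_l'-y_m)]$. Integrate it over $y_N',y_{N-1}',\dots,y_1'\le b$ in turn. Each finite lower limit duplicates the preceding column, so
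\begin{equation}\label{eq:cdf}
\PP_{\mathbf y}\bigl(X_N(t)\le b\bigr)=\det\Bigl[-\int_{\Re z=-c}z^{l-1-m}e^{tz^2/2+z(y_m-b)}\db z\Bigr]_{m,l=1}^N .
\end{equation}

\subsection{Multipoint formula}

Start $\mathbf X$ from the origin, and let $\pi(\tau)$ be the line occupied at time $\tau$ by the backward path from $(\tau_{k+1},N)$. This path is a geodesic from $(0,1)$ to $(\tau_{k+1},N)$. Put $v_0=v_k=0$ and $v_i=1/u_i$ for $1\le i<k$, and take the twists
\[
r_i(z)=\frac{1-v_iz}{1-v_{i-1}z}.
\]
These are constant multiples of \eqref{eq:twists}. By Proposition~\ref{prop:fredholm},
\[
\mathcal D^\circ(r):=\bigl[\theta_1^0\cdots\theta_k^0\,\epsilon_1\cdots\epsilon_k\bigr]\det(I+K^\circ)=\Bigl[\prod_i\theta_i^{N-p_i}\epsilon_i\Bigr]\mathcal T .
\]

\begin{theorem}\label{thm:finite}
On the event $\{\pi(\tau_\ell)>p_\ell\text{ for }1\le\ell\le k\}$, the vector $(X_{p_\ell}(\tau_\ell))_{\ell=1}^{k+1}$ has density
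\begin{equation}\label{eq:finite}
\mathsf p^\circ(\mathbf b)=-\oint\frac{\sum_S(-1)^{k-|S|}\,\mathcal D^\circ(r^S)}{\prod_{i=2}^{k-1}(u_{i-1}-u_i)}\db u_1\cdots\db u_{k-1},
\end{equation}
where all the $u_i$ run over one circle about $0$.
\end{theorem}

\begin{proof}
At first let the $u_i$ run over circles of distinct radii. Let $\Delta_i$ be the operation that extracts the coefficient of $\theta_i^{N-p_i}\epsilon_i$ and then subtracts the value with twist $1$ at junction $i$ from the value with twist $r_i$. Let $F_{\ell,\alpha}$ be the function $F_\ell$ of \eqref{eq:chain} for $\mu=z^{-\alpha}$.

Consider the event that the backward path from $(\tau_\ell,j)$ is on a line greater than $p_i$ at time $\tau_i$ for every $1\le i<\ell$. On this event, let $\varrho^\ell_j(\mathbf y)$ be the joint density of $X_{p_i}(\tau_i)$ at $b_i$, for $i<\ell$, and of $\mathbf X(\tau_\ell)$ at $\mathbf y+b_\ell$. We claim that for $1\le\ell\le k$,
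\begin{equation}\label{eq:induction}
\varrho^\ell_j(\mathbf y)=\prod_{i=1}^{\ell-1}\Bigl(\oint\frac{\db u_i}{u_i^2}\,\frac{\Delta_i}{v_i-v_{i-1}}\Bigr)\det\bigl[D^{m-p_\ell}(1-v_{\ell-1}D)^{-\one_{m\ge j}}F_{\ell,\alpha}(y_m)\bigr]_{m,\alpha} .
\end{equation}
For $\ell=1$ this is Warren's density. The determinant is the function $\Phi_j$ of \S\ref{sec:junction}, with $p=p_\ell$ and $v=v_{\ell-1}$.

\step{The inductive step.} Let $\ell<k$. By the Markov property,
\[
\varrho^{\ell+1}_{j'}(\mathbf y')=\sum_{j>p_\ell}\int_{\mathbb W_{p_\ell}}\varrho_j^\ell(\mathbf y)\,(C_{jj'}-C_{j+1,j'})(\mathbf y+b_\ell,\mathbf y'+b_{\ell+1})\,\mathrm d\mathbf y,
\]
with $t=\tau_{\ell+1}-\tau_\ell$. By \eqref{eq:C} and \eqref{eq:local}, the difference $C_{jj'}-C_{j+1,j'}$ equals $-\oint\Psi_j\,u_\ell^{-2}\db u_\ell$. Here $\Psi_j$ is formed with $v'=v_\ell$ and
\[
\hat H_l(z)=z^{l-p_{\ell+1}}(1-v_\ell z)^{-\one_{l\ge j'}}E_\ell(z)e^{-zy_l'},
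\]
integrated over the contour $\mathcal C$ belonging to $u_\ell$.

Suppose first that $\Re u_\ell<0$. Then $\mathcal C$ can be deformed to a line $\Re z=-c$ with $0<c<-\Re u_\ell$, and Theorem~\ref{thm:junction} applies. The entries of the determinant $Q$ are
\[
\int_\R(\mathcal J_\ell F_{\ell,\alpha})H_l=\int_{\mathcal C}\hat f_{\ell,\alpha}\hat H_l\db z=D^{l-p_{\ell+1}}(1-v_\ell D)^{-\one_{l\ge j'}}F_{\ell+1,\alpha}(y_l').
\]

With these entries, both sides of \eqref{eq:junction} are holomorphic in $u_\ell\in\C\setminus\{0\}$. To see this for the left side, note that the first row of $\Phi_j$ is negligible as $y_1\to-\infty$ by (F2), since $j>1$. Its last row is negligible as $y_N\to+\infty$ by (F1), since $\hat F_{\ell,\alpha}\in\mathscr F_{N-p_\ell}$. All other entries of $\Phi_j$ and $\Psi_j$ are at most exponential in $\max(|y_1|,|y_N|)$, locally uniformly in $u_\ell$.

The identity \eqref{eq:junction} therefore holds on the whole $u_\ell$-circle, and the same bounds allow the integrals to be exchanged. This proves \eqref{eq:induction} for $\ell+1$.

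\step{The last interval.} For initial data $\mathbf y$ we have $X_N(t)=\max_j(y_j+\xi_j)$, where the $\xi_j$ do not depend on $\mathbf y$. For almost every $\mathbf y$ the maximizing index is almost surely unique, and it is the origin of the backward path. Hence, on the event that the origin is $j$, the density of $X_N(t)$ at $b$ is $-\pa_{y_j}\PP_{\mathbf y}(X_N(t)\le b)$.

By \eqref{eq:cdf}, this density is $-\Psi_j$, formed with $v'=0$ and $\hat H_l=-z^{l-1-N}E_k$. Theorem~\ref{thm:junction} applies once more, and by \eqref{eq:A} the resulting determinant is $\mathcal T$. Thus
\[
\mathsf p^\circ=\oint\prod_{i=1}^{k-1}\frac{\db u_i}{u_i^2}\ \prod_{i=1}^k\frac{\Delta_i}{v_i-v_{i-1}}\ \mathcal T .
\]
Since $v_0=v_k=0$,
\[
\prod_{i=1}^k\frac1{v_i-v_{i-1}}=-\prod_{i=1}^{k-1}u_i^2\ \prod_{i=2}^{k-1}\frac1{u_{i-1}-u_i},
\]
which gives \eqref{eq:finite}. When $u_i=u_{i-1}$ we have $r_i=1$, and $\Delta_i$ gives zero. The singularities on these diagonals are therefore removable, and the circles may be merged.
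\end{proof}

\section{The Directed Landscape}\label{sec:landscape}

\head{System description.} Let $n\to\infty$ and $\delta=n^{-1/3}$. For $1\le\ell\le k+1$, set
\[
\tau_\ell=s_\ell+2x_\ell\delta,\qquad p_\ell=\lfloor ns_\ell\rfloor+1,\qquad b_\ell=\sqrt n\,(2s_\ell+2x_\ell\delta+a_\ell\delta^2).
\]

\head{References.} By \cite[Theorems 1.5 and 1.8]{DOV}, Brownian last passage percolation can be coupled with $\mathcal L$ so that, in probability,
\begin{equation}\label{eq:DOV}
n^{1/6}\bigl(X_{p_\ell}(\tau_\ell)-2s_\ell\sqrt n-2x_\ell n^{1/6}\bigr)\to h_\ell,\qquad
\frac{n\tau_\ell-\pi(\tau_\ell)}{2n^{2/3}}\to\Pi(s_\ell).
\end{equation}
For $\ell\le k$, the position $\Pi(s_\ell)$ maximizes a sum of two independent rescaled parabolic Airy processes. These are locally absolutely continuous with respect to Brownian motion \cite{CH}, so a fixed point is almost surely not a local maximum of the sum. Hence $\PP(\Pi(s_\ell)=x_\ell)=0$, and the indicator of $\{\pi(\tau_\ell)>p_\ell\}$ converges in probability to that of $\{\Pi(s_\ell)<x_\ell\}$.

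\subsection{Kernel asymptotics}

We now write $E_\ell^\circ$ for the symbols \eqref{eq:Efinite}, and $E_\ell$ again means \eqref{eq:E}. In every spectral variable, including the $u_i$, substitute $z\mapsto\sqrt n(1+\delta z)$. Also substitute $\epsilon_i\mapsto n^{-1/6}\epsilon_i$. Each Cauchy factor in $K^\circ\db w$ is paired with one differential, so the kernel keeps its form. Multiplying the symbols by constants conjugates $K^\circ$ by a factor that is constant on each block. We may therefore use the normalized symbols
\[
E_\ell^n(z)=E^\circ_\ell\bigl(\sqrt n(1+\delta z)\bigr)\big/E^\circ_\ell(\sqrt n).
\]
Call the resulting kernel $K^n$.

The lines $\Gamma_j$ of \eqref{eq:order} are kept and parametrized as $c+\ii\eta$. Each line with real part $c\le0$, including the $u$-contour $c=0$, is replaced by the circle
\[
z=\delta^{-1}\bigl((1+\delta c)e^{\ii\delta\eta}-1\bigr),\qquad|\eta|\le\pi/\delta .
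\]
This point tends to $c+\ii\eta$, and $|z|\le|c|+|\eta|$. Contours with parameters $c$ and $c'$ are at distance at least $|c-c'|$. Below, the constants $C,c_0>0$ do not depend on $n$ or on the $u_i$, and are uniform for $\mathbf a$ in a compact set.

\begin{lemma}\label{lem:symbols}
We have $E_\ell^n\to E_\ell$ locally uniformly. For large $n$, $|E_\ell^n|\le Ce^{-c_0\eta^2}$ on each $\Gamma_j$, and $|1/E^n_\ell|\le Ce^{-c_0\eta^2}$ on each $\gamma_m$ and $\gamma_m'$.
\end{lemma}

\begin{proof}
Let $s,x,a$ be the increments of $s_\ell,x_\ell,a_\ell$ from $\ell$ to $\ell+1$. Then $n_\ell=ns+O(1)$, and
\[
\log E_\ell^n(z)=n_\ell\log(1+\delta z)+n(s+2x\delta)\bigl(\delta z+\tfrac12\delta^2z^2\bigr)-n(2s+2x\delta+a\delta^2)\delta z .
\]
Since $n\delta^3=1$, Taylor expansion gives the limit $sz^3/3+xz^2-az$.

On the line $z=c+\ii\eta$, the inequality $\log(1+y)\le y$ gives
\[
\log\Bigl|\frac{E^n_\ell(z)}{E_\ell^n(c)}\Bigr|\le\frac{\delta^2\eta^2}2\Bigl(\frac{n_\ell}{(1+\delta c)^2}-n(s+2x\delta)\Bigr)=-\bigl(sc+x+o(1)\bigr)\eta^2 .
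\]
On the circle with parameter $c$, put $\phi=\delta\eta$ and $\rho=1+\delta c$. Using $\sin^2\phi\le2(1-\cos\phi)$,
\begin{align*}
\log\Bigl|\frac{E^n_\ell(c)}{E_\ell^n(z)}\Bigr|
&=n(s+2x\delta)\rho^2\sin^2\phi-n(2s+2x\delta+a\delta^2)\rho(1-\cos\phi)\\
&\le2n\delta\bigl(sc+x+o(1)\bigr)(1-\cos\phi).
\end{align*}
By the choice of $c_*$, $sc+x$ is positive on the lines and negative on the circles. The bound $1-\cos\phi\ge2\phi^2/\pi^2$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:det}
Suppose that the $\epsilon_i$ are bounded and that $|R_i^{\pm1}(z)|\le C(1+|z|)^2$ on the contours. Then the Fredholm series of $K^n$ is dominated by a convergent series that does not depend on $n$. If the $R_i$ converge locally uniformly near the limiting contours, then $\det(I+K^n)\to\det(I+K)$. The domination also holds for $K$. It continues to hold if $R_i$ in $J_i$ and $1/R_i$ in \eqref{eq:K} are replaced by unrelated functions obeying the same bound.
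\end{lemma}

\begin{proof}
Every Cauchy factor joins two different contours and is bounded. So are the factors $1-(\omega/z)^{n_m}$ and $1-(\omega/w)^{n_m}$, written here in the unscaled variables. In each term of the kernel, Lemma~\ref{lem:symbols} gives a Gaussian factor in $w$, in every $\zeta$, and, when $j>m+1$, in the variable $z$ of \eqref{eq:Gm}. These dominate the polynomial growth of the twists.

For $j=m+1$, the integral \eqref{eq:Gm} equals the residue $G_{ij}(\omega,w)$ plus an integral containing $(\omega/z)^{n_m}$. The latter runs over a contour of length $O(1/\delta)$, on which $|\omega/z|\le1-c_0\delta$. It is therefore $O\bigl(\delta^{-1}e^{-c_0n^{2/3}}(1+|w|)^2\bigr)$. The other truncation terms are small for the same reason.

It follows that $|K^n(\ell,w;m,\omega)|\le Ce^{-c_0\eta^2}$, where $\eta$ is the parameter of $w$. It also follows, by dominated convergence, that $K^n\to K$ pointwise. Hadamard's inequality bounds the $q$-th term of the Fredholm series by $C^qq^{q/2}/q!$, which gives the domination and the limit. The same estimates apply directly to $K$, and none of them used a relation between $R_i$ and $1/R_i$.
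\end{proof}

\subsection{Multipoint distribution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal D^n$ be the coefficient $\mathcal D$ formed from $K^n$. In \eqref{eq:finite}, the rescaling of the $\epsilon_i$ produces the factor $n^{k/6}$, and the rescaling of the $u_i$ produces $n^{1/6}$. Together they cancel the Jacobian of $\mathbf b\mapsto\mathbf a$. The density of the rescaled heights on the event of Theorem~\ref{thm:finite} is therefore
\begin{equation}\label{eq:pn}
\mathsf p^n(\mathbf a)=-\int\frac{\sum_S(-1)^{k-|S|}\,\mathcal D^n(r^S)}{\prod_{i=2}^{k-1}(u_{i-1}-u_i)}\db u_1\cdots\db u_{k-1},
\end{equation}
with the twists \eqref{eq:twists}.

\step{Step 1: Normalization of the twists.} Put $e_i=1/(u_i-1)$ for $1\le i<k$, and $e_0=e_k=0$. On the $u$-contour, $|e_i|\le\min\bigl(1,C/(1+|\eta_i|)\bigr)$. Multiplying by constants, we may take
\[
r_i(z)=\frac{1-(z-1)e_i}{1-(z-1)e_{i-1}},\qquad\text{so that}\qquad r_i(z)-1=\frac{(z-1)(e_{i-1}-e_i)}{1-(z-1)e_{i-1}} .
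\]
For $z$ on any of the other contours we have $|u_i-z|\ge1$, and hence
\[
|1-(z-1)e_i|^{-1}=\frac{|u_i-1|}{|u_i-z|}\le1+|z-1| .
\]
Writing $\kappa_i=|e_i-e_{i-1}|\le2$, we obtain
\begin{equation}\label{eq:twistbound}
|r_i^{\pm1}(z)-1|\le C\kappa_i(1+|z|)^2 .
\end{equation}

\step{Step 2: Decay in $u$.} We may assume that every $\kappa_i$ is positive. In the kernel, replace $r_i^{\pm1}$ by $1+\lambda_i(r_i^{\pm1}-1)/\kappa_i$. The determinant is then an entire function of $\lambda\in\C^k$. By \eqref{eq:twistbound} and Lemma~\ref{lem:det}, it is bounded by $C$ for $|\lambda_i|\le3$, $|\theta_i|=1$, and $|\epsilon_i|=1$.

The value $\lambda_i=\kappa_i$ gives the twist $r_i$, and $\lambda_i=0$ gives the twist $1$. The numerator in \eqref{eq:pn} is thus a Laurent coefficient of a mixed difference in $\lambda_1,\dots,\lambda_k$. By Cauchy's estimate, its modulus is at most
\[
C\prod_{i=1}^k\kappa_i=C\prod_{i=1}^{k-1}|e_i|^2\ \prod_{i=2}^{k-1}|u_{i-1}-u_i| .
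\]
The integrand in \eqref{eq:pn} is therefore bounded by $C\prod_i(1+|\eta_i|)^{-2}$. The same bound holds in \eqref{eq:main}, so that integral converges absolutely and is continuous in $\mathbf a$.

\step{Step 3: Passage to the limit.} By Lemma~\ref{lem:det} and dominated convergence, $\mathsf p^n\to\mathsf p$, boundedly on compact sets. For $\varphi\in C_c(\R^{k+1})$, the convergence \eqref{eq:DOV} now gives
\[
\E\bigl[\varphi(h_1,\dots,h_{k+1});\ \Pi(s_\ell)<x_\ell\text{ for }1\le\ell\le k\bigr]=\lim_{n\to\infty}\int\varphi\,\mathsf p^n=\int\varphi\,\mathsf p .
\]
This identifies the density and proves the theorem.
\end{proof}

\subsection{Bilinear equation}

\begin{proof}[Proof of Theorem~\ref{thm:KP}]
Multiply $E_k^n(z)$ by $\exp(t_1z+t_2z^2+t_3z^3)$, where $t_1,t_2,t_3$ are formal variables. Each Taylor coefficient of this factor and of its reciprocal is a polynomial in $z$, so the proof of Proposition~\ref{prop:fredholm} applies coefficient by coefficient. The only change is in the leading coefficients of Step~1. It shows that $\mathcal T$ and $\det(I+K^n)$ differ by a nonzero constant times the exponential of a linear form in $t_1,t_2,t_3$.

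The scaled variable is an affine function of the unscaled one. Column operations in \eqref{eq:A} therefore show that $\mathcal T$ is a constant multiple of a Wronskian $\det[\pa_{t_1}^{l-1}\phi_\alpha]$, where $\pa_{t_q}\phi_\alpha=\pa_{t_1}^q\phi_\alpha$ for $q=2,3$. Every such Wronskian satisfies
\[
\bigl[D_{t_1}^4+3D_{t_2}^2-4D_{t_1}D_{t_3}\bigr]\,\mathcal T\cdot\mathcal T=0 .
\]
This is a Pl\"ucker relation \cite{FN}, so it holds for formal series. The equation is unchanged when $\mathcal T$ is multiplied by the exponential of a linear form. Hence $\det(I+K^n)$ satisfies it too.

At $t_1=t_2=t_3=0$, the equation involves derivatives of order at most four. These insert polynomials into the integrands and multiply the number of terms at order $q$ of the Fredholm series by at most $Cq^4$. The estimates of Lemma~\ref{lem:det} are unaffected, so these derivatives converge to those of $\det(I+K)$. By \eqref{eq:E}, in the limit $\pa_{t_1}=-\pa_a$, $\pa_{t_2}=\pa_x$, and $\pa_{t_3}=3\pa_s$. Dividing by $12$ gives \eqref{eq:KP}.
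\end{proof}

\begin{remark}[Scope]
Theorem~\ref{thm:main} concerns one geodesic with fixed endpoints. The joint law of several geodesics would require several marks in Proposition~\ref{prop:marked}, and is not treated here.
\end{remark}

\begin{thebibliography}{dGMW23}

\bibitem[BPS23]{BPS} J. Baik, A. Prokhorov, and G. L. F. Silva, \emph{Differential equations for the KPZ and periodic KPZ fixed points}, Comm. Math. Phys. \textbf{401} (2023).

\bibitem[CH14]{CH} I. Corwin and A. Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. \textbf{195} (2014).

\bibitem[CS10]{CS} S. Chatterjee and G. M. Sch\"utz, \emph{Determinant representation for some transition probabilities in the TASEP with second class particles}, J. Stat. Phys. \textbf{140} (2010).

\bibitem[dGMW23]{dGMW} J. de Gier, W. Mead, and M. Wheeler, \emph{Transition probability and total crossing events in the multi-species asymmetric exclusion process}, J. Phys. A \textbf{56} (2023).

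\bibitem[DOV22]{DOV} D. Dauvergne, J. Ortmann, and B. Vir\'ag, \emph{The directed landscape}, Acta Math. \textbf{229} (2022); arXiv:1812.00309.

\bibitem[FN83]{FN} N. C. Freeman and J. J. C. Nimmo, \emph{Soliton solutions of the Korteweg--de Vries and Kadomtsev--Petviashvili equations: the Wronskian technique}, Phys. Lett. A \textbf{95} (1983).

\bibitem[Joh17]{Joh17} K. Johansson, \emph{Two time distribution in Brownian directed percolation}, Comm. Math. Phys. \textbf{351} (2017).

\bibitem[Joh19]{Joh19} K. Johansson, \emph{The two-time distribution in geometric last-passage percolation}, Probab. Theory Related Fields \textbf{175} (2019).

\bibitem[JR21]{JR} K. Johansson and M. Rahman, \emph{Multitime distribution in discrete polynuclear growth}, Comm. Pure Appl. Math. \textbf{74} (2021).

\bibitem[Liu22a]{Liu-multi} Z. Liu, \emph{Multipoint distribution of TASEP}, Ann. Probab. \textbf{50} (2022).

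\bibitem[Liu22b]{Liu-geo} Z. Liu, \emph{One-point distribution of the geodesic in directed last passage percolation}, Probab. Theory Related Fields \textbf{184} (2022).

\bibitem[LL25]{LL} Y. Liao and Z. Liu, \emph{Multipoint distributions of the KPZ fixed point with compactly supported initial conditions}, preprint (2025).

\bibitem[MFQR13]{MFQR} G. Moreno Flores, J. Quastel, and D. Remenik, \emph{Endpoint distribution of directed polymers in $1+1$ dimensions}, Comm. Math. Phys. \textbf{317} (2013).

\bibitem[MQR21]{MQR} K. Matetski, J. Quastel, and D. Remenik, \emph{The KPZ fixed point}, Acta Math. \textbf{227} (2021).

\bibitem[QR22]{QR} J. Quastel and D. Remenik, \emph{KP governs random growth off a 1-dimensional substrate}, Forum Math. Pi \textbf{10} (2022).

\bibitem[Rod26]{Rod} C. A. Rodriguez, \emph{Non-abelian Hirota--Miwa equations for the KPZ universality class}, arXiv:2608.02772.

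\bibitem[RV21]{RV} M. Rahman and B. Vir\'ag, \emph{Infinite geodesics, competition interfaces and the second class particle in the scaling limit}, arXiv:2112.06849.

\bibitem[Sch12]{Sch} G. Schehr, \emph{Extremes of $N$ vicious walkers for large $N$: application to the directed polymer and KPZ interfaces}, J. Stat. Phys. \textbf{149} (2012).

\bibitem[TW13]{TW} C. A. Tracy and H. Widom, \emph{On the asymmetric simple exclusion process with multiple species}, J. Stat. Phys. \textbf{150} (2013).

\bibitem[War07]{War} J. Warren, \emph{Dyson's Brownian motions, intertwining and interlacing}, Electron. J. Probab. \textbf{12} (2007).

\end{thebibliography}

\end{document}
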